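\documentclass[a4paper,11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\def\bR{\mathbb{R}}
\def\bE{\mathbb{E}}
\def\cE{\mathcal{E}}
\def\cH{\mathcal{H}}
\def\cK{\mathcal{K}}
\def\cN{\mathcal{N}}
\def\cQ{\mathcal{Q}}
\def\cR{\mathcal{R}}
\def\cS{\mathcal{S}}
\def\cV{\mathcal{V}}
\def\cY{\mathcal{Y}}
\def\eps{\varepsilon}
\def\ph{\varphi}
\def\fa{\mathfrak{a}}
\def\bW{\mathbf{W}}
\def\one{\mathbf{1}}
\def\wh{\widehat}
\def\wt{\widetilde}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dv}{div}

\title{Second Order Energy for Dilute Bose-Fermi Mixtures: \\ Matching Bounds for General Potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
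\maketitle

\begin{abstract}
We determine the ground state energy density of a dilute mixture of bosons and spin-polarized fermions with comparable densities, up to errors smaller than the Lee-Huang-Yang term. The mass ratio is arbitrary, and the repulsive interactions may have hard cores. The proof carries the two-scale construction of \cite{BBCOS1,BBCOS2} over to mixtures and complements it with a matching lower bound.
\end{abstract}

\section{Introduction}

Following the work of Huang-Yang \cite{HY} and Lee-Huang-Yang \cite{LHY} on gases with a single statistics, Saam \cite{Sa}, Albus-Gardiner-Illuminati-Wilkens \cite{AGIW} and Viverit-Giorgini \cite{VG} studied dilute mixtures of bosons and spin-polarized fermions. For small and comparable densities $\rho_B,\rho_F$, their prediction for the ground state energy per unit volume reads
\begin{equation}\label{eq:pred}
\frac35\kappa^2\rho_F+4\pi(1+\tau)\fa\,\rho_B\rho_F\big(1+c_\tau\kappa\fa\big)+4\pi\tau\fa_B\rho_B^2\Big(1+\frac{128}{15\sqrt\pi}(\rho_B\fa_B^3)^{1/2}\Big)+\dots
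\end{equation}
Here $\kappa=(6\pi^2\rho_F)^{1/3}$ is the Fermi momentum and $\tau=m_F/m_B$ is the mass ratio, in units with $2m_F=\hbar=1$. The boson-fermion and boson-boson scattering lengths are $\fa$ and $\fa_B$, and
\begin{equation}\label{eq:ctau}
c_\tau=\frac{3\tau(\tau^2-1-2\log\tau)}{2\pi(1+\tau)(1-\tau)^2}\,,\qquad c_1=\frac{3}{2\pi}\,.
\end{equation}
The term containing $c_\tau$ has order $\rho_B^{7/3}$, so it dominates the Lee-Huang-Yang term. It also appears in the energy of a mobile impurity in a Fermi sea \cite{Bi}. Second order formulas of this type underlie the theory of Bose-Fermi droplets; see \cite{FBLP}.

For each species alone, much is known. For bosons, the leading order is due to Dyson \cite{Dy} and Lieb-Yngvason \cite{LY}. The Lee-Huang-Yang term was obtained as a lower bound in \cite{FS1,FS2} and, for integrable potentials, as an upper bound in \cite{YY,BCS}. Recently, Basti, Brooks, Cenatiempo, Olgiati and Schlein proved the upper bound for hard spheres \cite{BBCOS1} and for general potentials \cite{BBCOS2}. For fermions with spin, the first interaction term was derived in \cite{LSS} and the Huang-Yang term in \cite{GHNS1,GHNS2}. Bose-Fermi mixtures have been studied rigorously in mean-field scalings; see \cite{CMMP}. We are not aware of a proof of (\ref{eq:pred}) in the thermodynamic limit, either as an upper or as a lower bound. In this paper we prove both.

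We consider $N_B$ bosons and $N_F$ spinless fermions on the torus $\Lambda=[-L/2;L/2]^3$, with Hamilton operator
\begin{equation}\label{eq:H}
H=H_B+\sum_{j=1}^{N_F}-\Delta_{y_j}+\sum_{i,j}V(x_i-y_j),\qquad H_B=\tau\sum_{i=1}^{N_B}-\Delta_{x_i}+\sum_{i<j}V_B(x_i-x_j).
\end{equation}
The potentials $V,V_B:\bR^3\to[0;\infty]$ are measurable and supported in a ball $B_{r_0}(0)$, and $H$ is defined through its quadratic form. The scattering lengths are given by
\begin{equation}\label{eq:defa}
g:=4\pi(1+\tau)\fa=\min_f\int(1+\tau)|\nabla f|^2+Vf^2,\qquad 8\pi\tau\fa_B=\min_f\int2\tau|\nabla f|^2+V_Bf^2,
\end{equation}
where $f-1\in\dot H^1(\bR^3)$. Let $E(N_B,N_F)$ be the ground state energy of $H$ on functions that are symmetric in the $x_i$ and antisymmetric in the $y_j$. Let $e_B(\rho_B)$ be the thermodynamic limit of $E(N_B,0)/L^3$; see \cite{R}.

\begin{theorem}\label{thm:main}
Let $V$ be even and $V_B$ be radial, with $\fa,\fa_B>0$. Let $\tau>0$, $c\geq1$ and $0<\delta<1/30$. Then there is $C>0$ such that, if $\rho_B$ is small enough and $c^{-1}\leq\rho_F/\rho_B\leq c$,
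\begin{equation}\label{eq:main}
\limsup\Big|\frac{E(N_B,N_F)}{L^3}-e_B(\rho_B)-\frac35\kappa^2\rho_F-g\rho_B\rho_F\big(1+c_\tau\kappa\fa\big)\Big|\leq C\rho_B^{5/2+\delta}
\end{equation}
as $L\to\infty$, $N_B/L^3\to\rho_B$ and $N_F/L^3\to\rho_F$.
\end{theorem}

By the lower bound of \cite{FS2} and the upper bound \cite[Theorem 1.1]{BBCOS2}, there is $\delta'>0$ with
\begin{equation}\label{eq:LHY}
e_B(\rho_B)=4\pi\tau\fa_B\rho_B^2\Big(1+\frac{128}{15\sqrt\pi}(\rho_B\fa_B^3)^{1/2}+O(\rho_B^{1/2+\delta'})\Big).
\end{equation}
Theorem \ref{thm:main} therefore establishes every term displayed in (\ref{eq:pred}), in particular for hard spheres.

\medskip

{\it Remark.} As in \cite{AGIW,VG}, the fermions do not interact with each other. A short-range interaction between them is expected to contribute only at order $\rho_F^{8/3}$. We do not treat the regime $\rho_F\sim\rho_B^{3/2}$, also discussed in \cite{VG}, where $\kappa^{-1}$ is comparable with the healing length.

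\medskip

From \cite{BBCOS1,BBCOS2} we take the structure of the trial state. A Jastrow factor describes correlations up to a short scale $\ell$, and a quasi-free state describes them at larger distances. The potential enters only through the measure $\Delta f$ and the integrable function $Vf^2$. Errors are controlled by local bounds on the number of particles, and the normalization is never computed. Here we apply this construction to the fermions, separately for each configuration of the bosons, as in a Born-Oppenheimer ansatz. The Bogoliubov transformation is replaced by a deformation of the Fermi sea in Thouless form \cite{Th}, whose kernel accounts for the recoil of the bosons. The bosons stay in their exact ground state, so that we need local bounds for ground states rather than for trial states.

For the lower bound we complete squares built with the same kernel. This technique goes back, in related settings, to \cite{FS1} for the potential energy and to \cite{CHN,GHNS2} for the kinetic energy of fermions. Our local bounds use Schr\"odinger inequalities in the spirit of \cite{HO}, and the localization of the kinetic energy by Dyson's lemma, as in \cite{LS}.

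\section{The trial state}\label{sec:trial}

We write $\rho=\rho_B$; thus $\rho_F$ and $\kappa^3$ are comparable with $\rho$. We fix a small $\eps>0$. The notation $a\lesssim b$ means $a\leq C\rho^{-C'\eps}b$, with $C'$ independent of $\eps$; in particular, it absorbs logarithms. We take $L\to\infty$ first and omit terms that vanish in this limit. Momentum integrals $\int dp$ stand for the Riemann sums $|\Lambda|^{-1}\sum_p$, whose limits carry the measure $d^3p/(2\pi)^3$.

For a function $h$, we denote by $h_x$ the periodization of $h(\cdot-x)$, and also the corresponding multiplication operator. For operators, $\|\cdot\|$, $\|\cdot\|_2$, $\|\cdot\|_1$ are the operator, Hilbert-Schmidt and trace norms, and $\langle Z,Z'\rangle=\tr Z^*Z'$. We use the scales
\begin{equation}\label{eq:scales}
\ell=\rho^{-2/15},\qquad \xi_*=\kappa^2\rho^{1/5},\qquad t_*=\kappa^{-2}\rho^{-1/10}.
\end{equation}

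Let $f$ be the minimizer defining $g$ in (\ref{eq:defa}), and set $W=(1+\tau)\Delta f$ and $U=Vf^2$. We apply \cite[Lemmas 2.1 and 2.2]{BBCOS2} to the potential $2V/(1+\tau)$. They show that $W$ is an even, non-negative measure of total mass $g$, supported in $|x|\leq r_0$, and that $0\leq1-f\leq\min\{1,C/|x|\}$. The Euler-Lagrange equation reads
\begin{equation}\label{eq:EL}
\langle W,\ph\rangle=\int Vf\ph\qquad\text{for all $\ph\in H^1$ with $\textstyle\int V|\ph|^2<\infty$.}
\end{equation}
Fix a smooth radial $0\leq\chi\leq1$, equal to one for $|x|\leq2$ and to zero for $|x|\geq4$. We define
\[ \omega(x)=\chi(x/\ell)(1-f(x)),\qquad W_\ell=W+(1+\tau)\Delta\omega .\]
Since $f$ is harmonic for $|x|>r_0$, the function $W_\ell$ is smooth and supported in $2\ell\leq|x|\leq4\ell$, with $|\nabla^jW_\ell|\leq C\ell^{-3-j}$. Moreover, $\|\nabla\omega\|_1+\|\omega\|_2^2\leq C\ell$, $\|\omega\|_1\leq C\ell^2$ and
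\begin{equation}\label{eq:omega}
|\wh\omega(k)|\leq C\min\{\ell^2,k^{-2}\},\qquad \Big|(1+\tau)\|\nabla\omega\|_2^2+\int U-g\Big|\leq\frac C\ell\,.
\end{equation}

Next, we describe the distribution of the bosons. Let $\Phi\geq0$ be a normalized function of $X=(x_1,\dots,x_{N_B})$, not necessarily symmetric. Let $\varrho^{(m)}$ be the $m$-point density of $\Phi^2$, summed over ordered $m$-tuples of distinct particles. We set
\[ \bE\,[\,\cdot\,]=\frac1{|\Lambda|}\int(\,\cdot\,)\,\Phi^2(X)\,dX,\qquad \cE_B[\Phi]=\frac{\langle\Phi,H_B\Phi\rangle}{|\Lambda|}\,. \]
Notice that $\bE$ is an expectation per unit volume. We call $\Phi$ {\it regular} if
\begin{equation}\label{eq:reg}
\cE_B[\Phi]\leq C\rho^2,\qquad \|\varrho^{(m)}\|_\infty\leq C_m\rho^m
\end{equation}
for all $m$ up to a large number depending only on $\eps$. Errors will be measured by
\begin{equation}\label{eq:R}
\cR=\rho^{7/3}\vartheta\geq\rho^{76/30},\qquad \vartheta=\rho^{1/5}+\Big(\frac{\cE_B[\Phi]}{4\pi\tau\fa_B\rho^2}-1\Big)_+ .
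\end{equation}
Let $E_*(N_B,N_F)\leq E(N_B,N_F)$ be the ground state energy of $H$ without any symmetry in the bosonic variables. For $N_F=0$ the two energies agree, and they are attained by a non-negative symmetric function. The next lemma is proved in Section \ref{sec:number}.

\begin{lemma}\label{lm:reg}
Let $0\leq N_F\leq C\rho|\Lambda|$, and let $\Psi$ be a normalized minimizer for $E_*(N_B,N_F)$. Then $\Phi(X)=\|\Psi(X,\cdot)\|$ is regular, if $\rho$ is small enough.
\end{lemma}

We switch off long-range correlations around bosons with many neighbours. Let $0\leq\zeta\leq1$ be smooth, equal to one on $[0;1]$ and to zero on $[2;\infty)$, and set
\[ z_i=\zeta\Big(\rho^\eps\sum_j\chi(\kappa(x_i-x_j))\Big),\qquad \varrho=\sum_iz_i\delta_{x_i}. \]
For every $X$, the measure $\varrho$ gives mass at most $2\rho^{-\eps}$ to any ball of radius $1/\kappa$. Let $n(y)$ be the number of bosons within distance $8/\kappa$ of $y$, and call boson $i$ {\it crowded} if $n(x_i)\geq\rho^{-\eps}$. From (\ref{eq:reg}) we have $\bE\sum_in(x_i)^m\leq C_m\rho$, and therefore
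\begin{equation}\label{eq:crowd}
\bE\sum_{i\text{ crowded}}n(x_i)^{10}\leq C\rho^{100}.
\end{equation}
Both $1-z_i$ and the derivatives of $z_i$ vanish unless $i$ is crowded. Furthermore, $z_i$ depends on at most $n(x_i)$ positions, with bounded derivatives. We call a term {\it negligible} if it is bounded by $\rho^{-10}$ times the square root of (\ref{eq:crowd}).

We now introduce the kernel describing correlations. Let $\xi_p=p^2-\kappa^2$ and $\xi=-\Delta-\kappa^2$. We define
\begin{gather*}
P=\one(\xi\leq0),\qquad P_-=\one(\xi<-\xi_*),\qquad P_0=\one(|\xi|\leq\xi_*),\\
\Pi=P_-+P_0,\qquad Q=1-\Pi,\qquad A=\xi Q,\qquad B=-\xi P_- .
\end{gather*}
We use the same letters for the corresponding sets and functions of the momentum. We split $Q=\sum_KQ_K$ over $K=\kappa,2\kappa,4\kappa,\dots$, with $Q_\kappa=Q\one(|q|\leq8\kappa)$ and $Q_K=\one(4K<|q|\leq8K)$ for $K>\kappa$. With $h_t=e^{t\tau\Delta}W_\ell$, we set
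\begin{equation}\label{eq:Tx}
T_x=T_x^S+T_x^L,\qquad T^S_x=-Q\omega_x\Pi,\qquad T_x^L=-\int_0^{t_*}Qe^{-tA}\,h_{t,x}\,e^{-tB}\Pi\,dt .
\end{equation}
Between plane waves with momenta $p\in\Pi$ and $q=p+k\in Q$, the operator $T_x$ has matrix element $|\Lambda|^{-1}\sigma(q,p)e^{-ik\cdot x}$, where
\begin{equation}\label{eq:sigma}
\sigma(q,p)=-\wh\omega(k)-\wh W_\ell(k)\frac{1-e^{-t_*D}}D,\qquad D=A_q+B_p+\tau k^2 .
\end{equation}
Thus $\sigma\simeq-\wh W/D$, and $\tau k^2$ is the recoil energy of the boson. We define
\[ T=\sum_iz_iT_{x_i},\qquad T_i'=z_i\nabla_{x_i}T_{x_i},\qquad T''=\sum_iz_i\Delta_{x_i}T_{x_i}, \]
and similarly $T^S$, $T^L$, $\Omega=\sum_iz_i\omega_{x_i}$ and $\bW=\sum_iz_iW_{x_i}$. We will also need
\begin{align}
r&=Q\bW\Pi+AT+TB-\tau T'',\label{eq:r}\\
M&=\Pi\Big(2\bW-\sum_iz_i^2U_{x_i}\Big)\Pi-T^*AT-\tau\sum_iT_i'^*\cdot T_i'+r^*T+T^*r,\label{eq:M}\\
\wt T&=T^LP+\Pi\Omega P,\nonumber
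\end{align}
and the operators $\wt T_i'$, obtained from $\wt T$ as $T_i'$ is obtained from $T$. Both our bounds will lead to the quantity
\begin{equation}\label{eq:Q}
\begin{split}
\cQ=\;&\rho\rho_F\Big(2g-\int U\Big)\\
&+\bE\Big[\|A^{1/2}TP\|_2^2+\|TB^{1/2}\|_2^2+\tau\sum_i\|T_i'P\|_2^2+2\re\langle\bW P,T\rangle\Big].
\end{split}
\end{equation}

Three elementary facts will be used repeatedly. First, let $u$ be a function, possibly vector-valued, with momenta $|k|\leq CK$ for some $K\geq\kappa$. Then the sum of $\sup|u|^2$ over a partition into cubes of side about $1/K$ is at most $CK^3\|u\|_2^2$. Hence
\begin{equation}\label{eq:samp}
\sum_iz_i|u(x_i)|^2\lesssim K^3\|u\|_2^2,\qquad \|\Pi h\Pi\|\leq C\rho\,\sup_x\int_{|y-x|\leq1/\kappa}|h(y)|\,dy .
\end{equation}
Second, for $|p|\leq10\kappa$, the image of $dp$ under $p\mapsto\xi_p$ has density at most $C\kappa$. Its image under $p\mapsto(\xi_p,\xi_{p+k})$ has density at most $C/|k|$, as one sees in cylindrical coordinates. Third, with $\ell_t=(t+\ell^2)^{1/2}$ and for $t\leq2t_*$,
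\begin{equation}\label{eq:heat}
|\nabla^jh_t(x)|\leq C\ell_t^{-3-j}e^{-2|x|/\ell_t},\qquad \|e^{-tB}\Pi\delta_y\|^2+\|e^{-tA}Q_\kappa\delta_y\|^2\leq\frac{C\kappa}{t+\kappa^{-2}}\,.
\end{equation}

The following lemma collects the properties of the kernels. Its proof is given in Appendix \ref{app:kernels}. We denote by $|Z(y)|$ the $L^2$-norm of the row $y'\mapsto Z(y,y')$ of the kernel of $Z$.

\begin{lemma}\label{lm:kernels}
Let $\Phi$ be regular.
\begin{itemize}
\item[i)] For every $X$ we have $\|T\|\lesssim\rho^{7/30}$, $\|\nabla T\|\lesssim\rho^{1/2}$, $\|T_i'\|_1\leq C\rho^{1/2}$ and
\begin{equation}\label{eq:rank1}
\big\|T_i'-z_i|Q\nabla\omega_{x_i}\rangle\langle\Pi\delta_{x_i}|\big\|_1\leq C\rho^{17/30}.
\end{equation}
\item[ii)] We have $\bE\|A^{-1/2}r\|_2^2\lesssim\cR$ and $\bE\|Q_KT\|_2^2\lesssim\kappa\cR/(K\xi_*)$. In particular, $\bE\|T\|_2^2\lesssim\cR/\xi_*$.
\item[iii)] For every $X$ and every operator $Z$,
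\[ \Big(\sum_i|\langle T_i',Z\rangle|^2\Big)^{1/2}\lesssim\rho^{9/20}\sum_KK^{-1/2}\|A^{1/2}Q_KZ\|_2\lesssim\rho^{17/60}\|A^{1/2}Z\|_2 .\]
\item[iv)] We have $M=g\Pi\varrho\Pi+M_1+M_2$, with self-adjoint $M_1,M_2$ satisfying $\|M_1\|\lesssim\rho^{34/30}$ for every $X$ and $\bE\|M_2\|_1\lesssim\cR$.
\item[v)] For every $X$ and $y$, we have $|\nabla\wt T(y)|^2+\sum_i|\wt T'_i(y)|^2\lesssim\rho\ell^{-4}$ and
\[ |\wt T(y)|\lesssim\rho^{1/2}\Big(\ell^{-2}+\sum_{j:\,|y-x_j|\geq2\ell}\frac{e^{-\kappa|y-x_j|}}{|y-x_j|}\Big). \]
\item[vi)] We have $|\cQ-g\rho\rho_F(1+c_\tau\kappa\fa)|\lesssim\cR$.
\end{itemize}
\end{lemma}

We can now define the trial state. Let $\Phi$ be a non-negative symmetric ground state of $H_B$. We introduce the Jastrow factor and a cutoff on the cores,
\[ J(y)=\prod_i\big(1-\omega(y-x_i)\big),\qquad \Theta(y)=\prod_i\big(1-\chi((y-x_i)/r_0)\big). \]
The orbitals of the fermions are generated by
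\begin{equation}\label{eq:F}
F=JP+\Theta\wt T=P+TP+Y,\qquad Y=(J-1+\Omega)P-(1-\Theta)\wt T .
\end{equation}
They vanish on all hard cores. Where bosons are dense, they can become almost linearly dependent. For this reason we let them leak into an auxiliary copy of $L^2(\Lambda)$. With $\beta=\rho^{8/15}$ and $G=\beta^{-1/2}PY$, we consider
\[ F\oplus G:\operatorname{Ran}P\to L^2(\Lambda)\oplus L^2(\Lambda). \]
Since $PF=P+PY$, we find, for every $X$ and every $u\in\operatorname{Ran}P$,
\begin{equation}\label{eq:gram}
\|Fu\|^2+\|Gu\|^2\geq\|u+PYu\|^2+\beta^{-1}\|PYu\|^2\geq(1+\beta)^{-1}\|u\|^2 .
\end{equation}
Fix a real orthonormal basis of $\operatorname{Ran}P$, and let $\psi_X$ be the normalized Slater determinant of its image under $F\oplus G$. It is real and symmetric in $X$. Our trial state is
\begin{equation}\label{eq:trial}
\Psi(X,\cdot)=\Phi(X)\,\psi_X .
\end{equation}
Tracing out the auxiliary space, we obtain a mixed state with $N_B$ bosons and with a number $\cN_F\leq N_0:=\tr P$ of fermions.

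Theorem \ref{thm:main} follows from the next two propositions, which are shown in Sections \ref{sec:upper} and \ref{sec:lower}.

\begin{proposition}\label{prop:upper}
In the state (\ref{eq:trial}), we have $|\Lambda|^{-1}\langle N_0-\cN_F\rangle\lesssim\cR$ and
\[ |\Lambda|^{-1}\big(\langle H-\kappa^2\cN_F\rangle-E(N_B,0)-\tr\xi P\big)-\cQ\lesssim\cR .\]
\end{proposition}

\begin{proposition}\label{prop:lower}
Let $\Psi$ be a normalized minimizer for $E_*(N_B,N_F)$, and let $\Phi(X)=\|\Psi(X,\cdot)\|$. Then
\[ \cE_B[\Phi]+\frac35\kappa^2\rho_F+\cQ-\frac{E_*(N_B,N_F)}{|\Lambda|}\lesssim\cR .\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For the lower bound, write $\cE_B[\Phi]=e_B(\rho)+d$, with $d\geq0$. By (\ref{eq:LHY}), $\cR\leq C\rho^{38/15}+C\rho^{1/3}d$. The second contribution is absorbed by $d$, if $\eps$ is small. Since $38/15=5/2+1/30$, the lower bound follows from Prop. \ref{prop:lower} and Lemma \ref{lm:kernels}, part vi).

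For the upper bound, $\Phi$ is the ground state of $H_B$, and so $\cR\leq C\rho^{38/15}$. We use the trial state with $\rho_F$ replaced by $\rho_F+2\rho^{19/10}$. This changes the explicit terms in (\ref{eq:main}) by at most $C\rho^{77/30}$. By Markov's inequality and Prop. \ref{prop:upper}, we have $\cN_F\geq N_F$ with probability at least $1-\beta$.

The operator $H-\kappa^2\cN_F-E(N_B,0)-\tr\xi P$ is non-negative and commutes with $\cN_F$. Hence, in some sector $\cN_F=N$ with $N_F\leq N\leq N_0$, its infimum is at most $(1-\beta)^{-1}$ times its expectation. That expectation is $O(\rho^2|\Lambda|)$, and $\beta\rho^2=\rho^{38/15}$. We conclude that
\[ |\Lambda|^{-1}\big(E(N_B,N)-E(N_B,0)-\tr(-\Delta)P\big)-\cQ\lesssim\rho^{38/15}. \]
Finally, $E(N_B,N_F)\leq E(N_B,N)$, because all terms in (\ref{eq:H}) are non-negative.
\end{proof}

\section{Number of bosons in small regions}\label{sec:number}

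In this section we prove Lemma \ref{lm:reg}. We then show that regular functions with low energy have almost Poissonian pair statistics on the scale $1/\kappa$. We abbreviate $\nabla_i=\nabla_{x_i}$.

\begin{proof}[Proof of Lemma \ref{lm:reg}]
We first bound the cost of adding a boson. Given a configuration $Z$ of at most $C\rho|\Lambda|$ particles, let $u(x,Z)=\min\{1,(\operatorname{dist}(x,Z)-r_0)_+\}$. Then
\[ \int u^2\,dx\geq\frac{|\Lambda|}2,\qquad \int\big(|\nabla_xu|^2+|\nabla_Zu|^2\big)dx\leq C\rho|\Lambda| .\]
We multiply a ground state by $u/\|u\|_{L^2(dx)}$. The new particle has no potential energy, and cross terms in the kinetic energy vanish because of the normalization. Thus
\begin{equation}\label{eq:mu}
E_*(N+1,N_F)\leq E_*(N,N_F)+C\rho\qquad\text{for }N<N_B .
\end{equation}
Since $|\nabla_i\Phi|\leq\|\nabla_i\Psi(X,\cdot)\|$, this gives $|\Lambda|\,\cE_B[\Phi]\leq E_*(N_B,N_F)-E_*(0,N_F)\leq C\rho^2|\Lambda|$.

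For a real Lipschitz function $w(X)$, the energy of $w\Psi$ equals $E_*\|w\Psi\|^2+\tau\sum_l\|(\nabla_lw)\Psi\|^2$. Let $I$ be a set of $m$ bosons, and let $V_I$ be the sum of the terms $V_B(x_i-x_j)$ involving one of them. We bound the energy of the remaining particles from below by $E_*(N_B-m,N_F)$. With (\ref{eq:mu}), we obtain
\begin{equation}\label{eq:SI}
\tau\sum_{i\in I}\|\nabla_i(w\Psi)\|^2+\langle w\Psi,V_Iw\Psi\rangle\leq Cm\rho\|w\Psi\|^2+\tau\sum_l\|(\nabla_lw)\Psi\|^2 .
\end{equation}

Let $\ell_0=\rho^{-1/2}$ and, for a fixed $x_0\in\Lambda$, let $\theta(x)=e^{-|x-x_0|/\ell_0}$. We set $s=1+\sum_l\theta(x_l)$ and $\Xi=s^{m/2}\Psi$. We apply (\ref{eq:SI}) with $I=\{i\}$ and $w=\theta(x_i)^{1/2}s^{m/2}$, for which $\sum_l|\nabla_lw|^2\leq C_m\rho w^2$. Summing over $i$, we find
\begin{equation}\label{eq:mom1}
\sum_i\int\theta(x_i)\big(\tau|\nabla_i\Xi|^2+V_{\{i\}}|\Xi|^2\big)\leq C_m\rho\int s^{m+1}\Phi^2 .
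\end{equation}
Divide $\Lambda$ into cubes of side $d$, with $2r_0\leq d\leq\ell_0$. Since $\fa_B>0$, there is a radial set $S$ of positive measure on which $V_B$ is bounded below by a positive constant. If $x_j$ lies in a cube, at least one eighth of $x_j+S$ lies in the same cube. The Sobolev-Poincar\'e inequality $\|v-\bar v\|_6\leq C\|\nabla v\|_2$, with $\bar v$ the average of $v$, therefore gives
\[ \int|v|^2\leq Cd^3\int\big(|\nabla v|^2+V_B(\cdot-x_j)|v|^2\big) \]
on this cube. We use this for every boson that is not alone in its cube. The l.h.s. of (\ref{eq:mom1}) is then at least $C^{-1}d^{-3}\int s^m(s-1-C\ell_0^3/d^3)\Phi^2$. Choosing $d^{-3}$ to be a large multiple of $\rho$, depending on $m$, we obtain $\int s^{m+1}\Phi^2\leq C_m\rho\ell_0^3\int s^m\Phi^2$. By induction,
\begin{equation}\label{eq:mom2}
\int s^m\Phi^2\leq C_m(\rho\ell_0^3)^m ,
\end{equation}
uniformly in $x_0$.

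Finally, we apply (\ref{eq:SI}) with $w$ depending only on the variables in $I$. Expanding the square, the terms $\|(\nabla_iw)\Psi\|^2$ cancel. Summing over $I$, we get $\int\nabla w^2\cdot\nabla\varrho^{(m)}\leq C_m\rho\int w^2\varrho^{(m)}$. This means that $-\Delta\varrho^{(m)}\leq C_m\rho\,\varrho^{(m)}$ on $\Lambda^m$, and hence
\[ \varrho^{(m)}\leq e^{C_m}\,e^{\ell_0^2\Delta}\varrho^{(m)} .\]
The heat kernel on $\Lambda$ at time $\ell_0^2$ is at most $C\ell_0^{-3}e^{-|x|/\ell_0}$. By H\"older's inequality and (\ref{eq:mom2}), the r.h.s. is bounded by $C_m\rho^m$.
\end{proof}

For $k\neq0$, we define $\cS(k)=\bE|\sum_ie^{-ik\cdot x_i}|^2$ and $\cS_z(k)=\bE|\wh\varrho(k)|^2$. Integrals involving these functions exclude $k=0$.

\begin{lemma}\label{lm:S}
Let $\Phi$ be regular. For every even function $\cV$ on $\Lambda$ with summable Fourier coefficients,
\begin{equation}\label{eq:poisson}
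\Big|\int\wh\cV(k)\big(\cS(k)-\rho\big)dk\Big|\leq C\rho^2\vartheta\Big(\|\cV\|_1+\kappa^{-2}\int\frac{|\wh\cV(k)|}{|k|}dk\Big).
\end{equation}
For every radial, non-increasing $w\geq0$,
\begin{equation}\label{eq:layer}
\int w(k)\,\cS_z(k)\,dk\leq C\rho\int_{\bR^3}w+C\rho^2\vartheta\,w(0).
\end{equation}
\end{lemma}

\begin{proof}
Let $R=\rho^{-1/4}$ and $R'=\rho^{-2/5}$. Let $\mathsf s$ be the part of $|\Lambda|^{-1}\sum_i\int|\nabla_i\Phi|^2$ coming from configurations with no other boson within distance $R$ of $x_i$. For a vector field $\cK$, we integrate by parts in $x_i$ and apply Cauchy-Schwarz, separately on these configurations and on their complement. By (\ref{eq:reg}),
\[ \bE\sum_i\Big|\sum_{j\neq i}\cK(x_i-x_j)\Big|^2\leq C\rho^2\big(\|\cK\|_2^2+\rho\|\cK\|_1^2\big). \]
If we insert the factor $\sum_{l\neq i}\one(|x_i-x_l|\leq R)$, this bound is multiplied by $C\rho R^3=C\rho^{1/4}$, apart from a term $C\rho^2\|\cK\|^2_{L^2(B_R)}$ due to $j=l$. Therefore
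\begin{equation}\label{eq:div}
\Big|\bE\sum_{i\neq j}\dv\cK(x_i-x_j)\Big|\leq C\rho\big(\mathsf s^{1/2}+\rho^{9/8}\big)\big(\|\cK\|_2+\rho^{1/2}\|\cK\|_1\big)+C\rho^2\|\cK\|_{L^2(B_R)} .
\end{equation}

Let $u$ be the uniform probability density on $R-1\leq|x|\leq R$. Dyson's lemma \cite[Lemma 2.5]{LSSY} states that
\[ \int\tau|\nabla v|^2+\tfrac12V_B|v|^2\geq4\pi\tau\fa_B\int u|v|^2 \]
on every convex set containing the origin. We apply it in the variable $x_i$, on the Voronoi cells of the other bosons intersected with balls of radius $R$. Estimating the contribution of triples by (\ref{eq:reg}), we find
\begin{equation}\label{eq:dyson}
\cE_B[\Phi]\geq\tau\mathsf s+4\pi\tau\fa_B\,\bE\sum_{i\neq j}u(x_i-x_j)-C\rho^{9/4}.
\end{equation}
Let $u'$ be a smooth radial probability density, obtained by rescaling a fixed one, supported in $|x|\leq R'$ and with $\wh u'\geq0$. Then $u-u'=\dv\cK$, for a radial field supported in $|x|\leq R'$ with
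\[ |\cK(x)|\leq C|x|^{-2}\one(|x|\geq R-1)+C|x|/R'^3 .\]
Thus $\|\cK\|_2+\rho^{1/2}\|\cK\|_1\leq C\rho^{1/10}$ and $\|\cK\|_{L^2(B_R)}\leq C\rho^{1/4}$. Moreover,
\[ \bE\sum_{i\neq j}u'(x_i-x_j)=\rho^2-\rho u'(0)+\int\wh u'\,\cS\,dk ,\]
where $\rho u'(0)\leq C\rho^{11/5}$. Inserting this identity and (\ref{eq:div}) in (\ref{eq:dyson}), and recalling (\ref{eq:R}), we arrive at
\begin{equation}\label{eq:var}
\mathsf s+\int_{|k|\leq1/R'}\cS(k)\,dk\leq C\rho^2\vartheta .
\end{equation}

Let $\Gamma$ denote the bracket on the r.h.s. of (\ref{eq:poisson}). By (\ref{eq:var}), the contribution of $\chi(4R'k)\wh\cV(k)$ to the l.h.s. is at most $C\rho^2\vartheta\Gamma$. The remainder is the Fourier transform of $\dv\cK$, with
\[ \wh\cK=-ik|k|^{-2}\big(1-\chi(4R'k)\big)\wh\cV .\]
Here $\|\cK\|_1\leq CR'\Gamma$ and $\|\cK\|_\infty\leq\kappa^2\Gamma$. Hence $\|\cK\|_2+\rho^{1/2}\|\cK\|_1\leq C\rho^{1/10}\Gamma$ and $\|\cK\|_{L^2(B_R)}\leq C\rho^{7/24}\Gamma$. Now (\ref{eq:poisson}) follows from (\ref{eq:div}) and (\ref{eq:var}).

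Next, we claim that $\int_{|k|\leq K}\cS\leq C(\rho K^3+\rho^2\vartheta)$ for all $K$. For $K\leq\kappa$, this is (\ref{eq:poisson}) with $\wh\cV=e^{-k^2/K^2}$. For $K\geq\kappa$, it follows from $\varrho^{(2)}\leq C\rho^2$, by testing against a positive definite bump of width $1/K$. The same test and (\ref{eq:crowd}) show that $\sum_i(1-z_i)\delta_{x_i}$ contributes at most $C\rho^{100}(\kappa+K)^3$. The claim therefore holds for $\cS_z$ as well, and (\ref{eq:layer}) follows from the layer cake representation of $w$.
\end{proof}

\section{Energy of the trial state}\label{sec:upper}

We now prove Prop. \ref{prop:upper}. First we show that the correction $Y$ in (\ref{eq:F}) is small.

\begin{lemma}\label{lm:Y}
We have
\[ \bE\Big[\|Y\|_2^2+\|\nabla Y\|_2^2+\sum_i\|\nabla_iY\|_2^2\Big]\lesssim\cR,\qquad \bE\Big[\|G\|_2^2+\sum_i\|\nabla_iG\|_2^2\Big]\lesssim\cR .\]
\end{lemma}

\begin{proof}
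Terms where a derivative acts on a factor $z_j$ are negligible, and so is the contribution of $\sum_i(1-z_i)\omega_{x_i}P$. For the other terms, we prove the first bound with an additional weight $n(y)$ in the integral over the rows.

The function $J-1+\sum_i\omega_{x_i}$, its gradient in $y$ and the $\ell^2$-norm of its gradient in $X$ are all bounded by $\sum_{i\neq j}(\omega_{x_i}+|\nabla\omega_{x_i}|)\omega_{x_j}$. The rows of $P$ and $\nabla P$ have norm at most $C\rho^{1/2}$. By (\ref{eq:reg}), the first term in $Y$ contributes at most
\[ C\rho^3\|\omega\|_{H^1}^2\|\omega\|_2^2\leq C\rho^3\ell^2\leq C\cR .\]
Here we used that every additional boson gives a factor bounded by $C\rho\kappa^{-3}\leq C$.

Let $n_0(y)$ be the number of bosons within distance $4r_0$ of $y$. Then $1-\Theta$ and its derivatives are bounded by $Cn_0$. These bosons do not appear in the sum in Lemma \ref{lm:kernels}, part v). With (\ref{eq:reg}), the second term in $Y$ therefore contributes
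\[ \lesssim\rho^2\big(\ell^{-4}+\rho\kappa^{-1}+\rho^2\kappa^{-4}\big)\lesssim\rho^{38/15}. \]

If the rows of $Z$ vanish outside the balls $B_{4\ell}(x_j)$, then duality and the bound on suprema stated before (\ref{eq:samp}) give $\|PZ\|_2^2\leq C\rho\ell^3\int n(y)|Z(y)|^2dy$. We apply this to $Y$ and $\nabla_iY$. Since $\rho\ell^3\leq\beta$, the bound for $G$ follows.
\end{proof}

\begin{proof}[Proof of Prop. \ref{prop:upper}]
Let $\wt P$ be the projection onto the range of $F\oplus G$, and let $\gamma$ be its compression to the physical space. From (\ref{eq:gram}), $\wt P\leq(1+\beta)(F\oplus G)(F\oplus G)^*$. This gives $N_0-\tr\gamma\leq2\|G\|_2^2$, and hence the first claim. It also gives $\gamma\leq(1+\beta)FF^*$.

Set $Z=F-P=TP+Y$. For $u\in\operatorname{Ran}P$, the number $\langle u,(1-\gamma)u\rangle$ is the squared distance of $u\oplus0$ from $\operatorname{Ran}\wt P$. It is therefore at most $\|Zu\|^2+\|Gu\|^2$. Since the orbitals are real,
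\[ \|\nabla_i\psi_X\|^2=\big\|(1-\wt P)\nabla_i(F\oplus G)(F^*F+G^*G)^{-1/2}\big\|_2^2\leq(1+\beta)\big(\|\nabla_iZ\|_2^2+\|\nabla_iG\|_2^2\big). \]
There are no cross terms with $\nabla_i\Phi$, because $\|\psi_X\|=1$. Let $\xi_\pm\geq0$ be the positive and negative parts of $\xi$, and define
\[ \cK(Z)=\|\xi_+^{1/2}Z\|_2^2+\|Z\xi_-^{1/2}\|_2^2+\tau\sum_i\|\nabla_iZ\|_2^2 .\]
With Lemma \ref{lm:Y}, we obtain
\begin{equation}\label{eq:up1}
\frac{\langle H-\kappa^2\cN_F\rangle-E(N_B,0)-\tr\xi P}{|\Lambda|}-(1+\beta)\,\bE\Big[\cK(Z)+\sum_i\tr F^*V_{x_i}F\Big]\lesssim\cR .
\end{equation}
Since $\beta\rho^2\leq\cR$, it is enough to compare the last expectation with $\cQ$.

We expand $\cK(TP+Y)$. By Lemma \ref{lm:Y}, $\bE\,\cK(Y)\lesssim\cR$. In the other terms we replace $\nabla_iT$ by $T_i'$, with a negligible error. We also replace $\xi_-$ by $B$, with an error $\lesssim\xi_*\bE(\|T\|_2^2+\|Y\|_2^2)\lesssim\cR$. In the cross term we integrate by parts,
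\[ \bE\sum_i\langle T_i'P,\nabla_iY\rangle=-\bE\langle T''P,Y\rangle-\frac2{|\Lambda|}\sum_i\int\Phi\,\nabla_i\Phi\cdot\langle T_i',Y\rangle\,dX ,\]
up to a negligible term containing $\nabla_iz_i$. By Lemma \ref{lm:kernels}, part iii), the last term is $\lesssim\rho\,\rho^{17/60}\cR^{1/2}\leq\cR$. From (\ref{eq:r}), the cross term is therefore given by
\[ 2\re\bE\big[\langle rP,Y\rangle+\langle\Pi\bW P,Y\rangle-\langle\bW P,Y\rangle\big]. \]
The first contribution is $\lesssim\cR$, by Lemma \ref{lm:kernels}, part ii). The second is $\lesssim\rho^{3/2}\cR^{1/2}\leq\cR$, because $\|\Pi\bW\Pi\|\lesssim\rho$.

We combine the third contribution with the potential energy. For $|y-x_i|\leq2r_0$ we have $F=JP$ and $J=f(y-x_i)J_i$, where $J_i=\prod_{j\neq i}(1-\omega_{x_j})$. With (\ref{eq:EL}), we find
\[ \langle W_{x_i}P,F\rangle=\rho_F\int U_{x_i}J_i,\qquad \tr F^*V_{x_i}F=\rho_F\int U_{x_i}J_i^2 .\]
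Since $Y=F-P-TP$, it follows that, up to negligible terms,
\[ \begin{split}
&-2\re\langle\bW P,Y\rangle+\sum_i\tr F^*V_{x_i}F\\
&\qquad=2\re\langle\bW P,T\rangle+N_B\rho_F\Big(2g-\int U\Big)+\rho_F\sum_i\int U_{x_i}(1-J_i)^2 .
\end{split}\]
The last term has expectation at most $C\rho^3\|\omega\|_1\leq C\cR$. Together with $\cK(TP)$, the other two terms reproduce (\ref{eq:Q}).
\end{proof}

\section{Energy of the ground state}\label{sec:lower}

In this section we prove Prop. \ref{prop:lower}. By Lemma \ref{lm:reg}, $\Phi$ is regular. We write $\Psi(X,\cdot)=\Phi(X)\psi_X$, and denote by $0\leq\gamma\leq1$ the one-particle density matrix of $\psi_X$. We define
\[ \alpha=Q\gamma\Pi,\qquad \nu=\Pi\gamma\Pi-P,\qquad \alpha_1=(Q-T)\gamma\Pi, \]
so that $\alpha=TP+T\nu+\alpha_1$. Let $n_p=|(\gamma-P)(p,p)|$. From $\gamma^2\leq\gamma$ we have
\begin{equation}\label{eq:col}
\sum_{p'}|(\gamma-P)(p',p)|^2\leq n_p .
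\end{equation}
The distance of $\gamma$ from the Fermi sea deformed by $T$ is measured by
\[ \cH=\bE\Big[\tr A(Q-T)\gamma(Q-T)^*+\tr B(1+T)^*(1-\gamma)(1+T)+\sum_{p\in P_0}|\xi_p|n_p\Big]\geq0 .\]
Finally, let $b_i=d\Gamma(T_i'^*)$, a vector of three operators acting on the fermions.

\begin{lemma}\label{lm:squares}
Up to negligible terms,
\[ \frac{E_*(N_B,N_F)}{|\Lambda|}\geq\cE_B[\Phi]+\frac35\kappa^2\rho_F+\cQ+\cH+\mathrm I+\mathrm{II}+\mathrm{III}+\mathrm{IV}, \]
where
\begin{align*}
\mathrm I&=2\re\bE\langle r,\alpha_1\rangle,\qquad\qquad \mathrm{II}=\bE\tr M\nu,\\
\mathrm{III}&=-\frac{4\tau}{|\Lambda|}\sum_i\int\Phi\,\nabla_i\Phi\cdot\re\langle T_i',\alpha_1+T\nu\rangle\,dX,\\
\mathrm{IV}&=-2\tau\,\bE\sum_i\big(\|b_i\psi_X\|^2+\re\langle\psi_X,b_i\cdot b_i\,\psi_X\rangle\big).
\end{align*}
\end{lemma}

\begin{proof}
We complete three squares. The kinetic energy density of the fermions is $\frac35\kappa^2\rho_F+\bE\tr\xi(\gamma-P)$. Expanding $\cH$ and dropping the non-negative term $\tr BT^*\gamma T$, we find
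\begin{equation}\label{eq:sq1}
\bE\tr\xi(\gamma-P)\geq\cH+\bE\big[2\re\langle AT+TB,\alpha\rangle-\tr T^*AT\gamma-\|TB^{1/2}\|_2^2\big].
\end{equation}

For the potential energy, we use $\int V_{x_i}|u-z_if_{x_i}\Pi u|^2\geq0$ for the eigenfunctions $u$ of $\gamma$. Applying (\ref{eq:EL}) to the cross term, we obtain
\begin{equation}\label{eq:sq2}
\sum_i\tr V_{x_i}\gamma\geq2\re\langle Q\bW\Pi,\alpha\rangle+\tr\Pi\Big(2\bW-\sum_iz_i^2U_{x_i}\Big)\Pi\gamma .
\end{equation}

For the bosons, let $O_i=b_i+b_i^*$, with expectation $\bar O_i=2\re\langle T_i',\alpha\rangle$ in $\psi_X$. The vector $(O_i-\bar O_i)\Psi$ is orthogonal to $\psi_X$, and $\nabla_i\Phi=\re\langle\psi_X,\nabla_i\Psi\rangle$. Hence, for fixed $X$,
\[ \|\nabla_i\Psi\|^2\geq|\nabla_i\Phi|^2+2\re\langle\nabla_i\Psi,(O_i-\bar O_i)\Psi\rangle-\|O_i\Psi\|^2 .\]
We integrate over $X$, and we integrate the term $2\re\langle\nabla_i\Psi,O_i\Psi\rangle$ by parts. For each component, we use
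\[ O_i^2=[b_i,b_i^*]+2b_i^*b_i+b_i^2+b_i^{*2},\qquad [b_i,b_i^*]\leq d\Gamma(T_i'^*T_i'). \]
The term containing $\nabla_iz_i$ is negligible, by Lemma \ref{lm:kernels}, part i). We arrive at
\begin{equation}\label{eq:sq3}
\begin{split}
\frac\tau{|\Lambda|}\sum_i\big(\|\nabla_i\Psi\|^2-\|\nabla_i\Phi\|^2\big)\geq\;&-\tau\,\bE\Big[2\re\langle T'',\alpha\rangle+\sum_i\tr T_i'^*\cdot T_i'\gamma\Big]+\mathrm{III}+\mathrm{IV}\\
&-\frac{4\tau}{|\Lambda|}\sum_i\int\Phi\,\nabla_i\Phi\cdot\re\langle T_i',TP\rangle\,dX .
\end{split}
\end{equation}
After another integration by parts, and up to negligible terms, the last line equals
\begin{equation}\label{eq:sq4}
2\tau\,\bE\Big[\re\langle T'',TP\rangle+\sum_i\|T_i'P\|_2^2\Big].
\end{equation}
In the sum of (\ref{eq:sq1}), (\ref{eq:sq2}) and (\ref{eq:sq3}), the terms containing $\alpha$ explicitly add up to $2\re\langle r,\alpha\rangle$. Inserting $\alpha=T\Pi\gamma\Pi+\alpha_1$, we obtain $\mathrm I$ and the operator (\ref{eq:M}), tested against $P+\nu$. By (\ref{eq:r}), the sum of $\bE[\tr MP-\|TB^{1/2}\|_2^2]$ and (\ref{eq:sq4}) equals $\cQ$, up to negligible terms.
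\end{proof}

To bound the error terms, we set $\cY=\cH+\cR$. Since $\gamma^2\leq\gamma$, we have
\begin{equation}\label{eq:a1}
\bE\|A^{1/2}\alpha_1\|_2^2\leq\cY,\qquad \bE\|(1-\gamma)(1+T)B^{1/2}\|_2^2\leq\cY .
\end{equation}
Let $\cN_K,\cN_Q,\cN_-,\cN_0$ be the values of $\bE\sum_pn_p$ with $p$ restricted to $Q_K,Q,P_-,P_0$, respectively. The triangle inequality and Lemma \ref{lm:kernels}, part ii), give the first two bounds in
\begin{equation}\label{eq:N}
\cN_K\lesssim\frac{\kappa\cY}{K\xi_*}\,,\qquad \cN_Q+\cN_-\lesssim\frac\cY{\xi_*}\,,\qquad \cN_0\leq C(\kappa\cY)^{1/2}.
\end{equation}
The third holds because $n_p\leq1$ implies $\cN_0\leq\cH/x+C\kappa x$ for every $x>0$.

\begin{lemma}\label{lm:errors}
We have
\[ |\mathrm I|+|\mathrm{II}|+|\mathrm{III}|+|\mathrm{IV}|\lesssim\rho^{2/15}\cY+\cR^{1/2}\cY^{1/2}+\cR^{3/4}\cY^{1/4}. \]
\end{lemma}

\begin{proof}
We will use $\cR^{1/2}\geq\rho^{38/30}$ and $\cR^{1/4}\geq\rho^{19/30}$. The bound $|\mathrm I|\lesssim\cR^{1/2}\cY^{1/2}$ follows from (\ref{eq:a1}) and Lemma \ref{lm:kernels}, part ii).

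To estimate $\mathrm{II}$, we use Lemma \ref{lm:kernels}, part iv). Since $\|\nu\|\leq1$, the contribution of $M_2$ is $\lesssim\cR$. Up to $o(|\Lambda|)$, we have $\tr\nu=-\tr Q\gamma$. The spatial average of $\varrho$ therefore contributes at most $C\rho\,\cN_Q\lesssim\rho^{2/15}\cY$. Let $\wt\varrho$ be $\varrho$ minus its average, and let $M_0=g\Pi\wt\varrho\,\Pi+M_1$. By (\ref{eq:samp}), $\|M_0\|\lesssim\rho$. We decompose
\[ \nu=P_-\nu P_-+\nu_1+\nu_2 \]
with
\[ \nu_1=-\big(P_0\gamma QTP_-+\text{h.c.}\big),\qquad \nu_2=P_0\nu P_0-\big(P_0(1-\gamma)(1+T)P_-+\text{h.c.}\big). \]
The operator $P_-\nu P_-$ is non-positive, so it contributes $\lesssim\rho\,\cN_-\lesssim\rho^{2/15}\cY$. By (\ref{eq:col}), $\bE\|P_0\gamma Q\|_2^2\leq\cN_0$. Hence
\[ |\bE\tr M_0\nu_1|\lesssim\rho\,(\kappa\cY)^{1/4}(\cR/\xi_*)^{1/2}\lesssim\rho^{39/60}\cR^{1/2}\cY^{1/4}\leq\cR^{3/4}\cY^{1/4}. \]
Let $d(p,p')=|\xi_p|+|\xi_{p'}|+\rho^4$. From (\ref{eq:col}) and (\ref{eq:a1}), we have $\bE\sum_{p,p'}d(p,p')|\nu_2(p,p')|^2\leq C\cY$. Every non-zero matrix element of $\nu_2$ has an index in $P_0$. Thus
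\[ |\bE\tr M_0\nu_2|^2\leq C\cY\;\bE\sum_{p\in P_0,\,p'\in\Pi}\frac{|M_0(p',p)|^2}{d(p,p')}\,. \]
The contribution of $M_1$ to the last expectation is $\lesssim\kappa\rho^{68/30}\leq C\cR$. The contribution of $\wt\varrho$ is $\lesssim\int w\,\cS_z$, with $w(k)=\min\{\kappa,\xi_*/|k|\}\one(|k|\leq4\kappa)$. By (\ref{eq:layer}), it is $\lesssim\rho\xi_*\kappa^2+\rho^2\vartheta\kappa\lesssim\cR$. This gives the claim for $\mathrm{II}$.

For $\mathrm{III}$ we use Cauchy-Schwarz, $\cE_B[\Phi]\leq C\rho^2$ and Lemma \ref{lm:kernels}, part iii). The term containing $\alpha_1$ is $\lesssim\rho^{77/60}\cY^{1/2}\leq\cR^{1/2}\cY^{1/2}$. For the other term, we observe that $\|Q_KT\|\leq\min\{\|T\|,C\|\nabla T\|/K\}$. Therefore
\[ \sum_KK^{-1/2}\|A^{1/2}Q_KT\nu\|_2\leq C\big(\|T\|\,\|\nabla T\|\big)^{1/2}\|\nu\|_2\lesssim\rho^{11/30}\|\nu\|_2 .\]
Since $\bE\|\nu\|_2^2\leq\cN_0+\cN_-$, this term is
\[ \lesssim\rho^{109/60}\big((\kappa\cY)^{1/4}+(\cY/\xi_*)^{1/2}\big)\lesssim\cR^{3/4}\cY^{1/4}+\cR^{1/2}\cY^{1/2}. \]

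Finally, we consider $\mathrm{IV}$, one component at a time. Let $b_i^0=z_ia^*(\Pi\delta_{x_i})a(Q\nabla\omega_{x_i})$. This operator commutes with $b_i$, and its square vanishes by the Pauli principle. Hence $b_i^2=(b_i-b_i^0)(b_i+b_i^0)$, where $\|b_i-b_i^0\|\leq C\rho^{17/30}$ by (\ref{eq:rank1}). We claim that, for every $X$,
\begin{equation}\label{eq:bpsi}
\Big(\sum_i\|b_i\psi_X\|^2+\|b_i^0\psi_X\|^2\Big)^{1/2}\lesssim\sum_K\big(\rho K\tr Q_K\gamma\big)^{1/2}.
\end{equation}
For $b_i^0$, we apply (\ref{eq:samp}) to $x\mapsto a(Q_K\nabla\omega_x)\psi_X$, and we use $|q\,\wh\omega(q)|\leq C/K$ on $Q_K$.

For $b_i$, we apply (\ref{eq:samp}) to $x\mapsto\nabla_xd\Gamma(T_x^*Q_K)\psi_X$. By (\ref{eq:Tx}), this function equals $-\nabla\omega*v_0-\int_0^{t_*}\nabla h_t*v_t\,dt$, where
\[ v_t(y)=a^*(e^{-tB}\Pi\delta_y)\,a(e^{-tA}Q_K\delta_y)\psi_X,\qquad \|v_t\|_2^2\leq\frac{C\kappa}{t+\kappa^{-2}}\tr Q_K\gamma .\]
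We have $|k\,\wh h_t(k)|\leq C|k|e^{-\tau tk^2}$. If $K>\kappa$, then $v_t$ only contains momenta comparable with $K$. If $K=\kappa$, it only contains momenta $|k|\leq C\kappa$, where the multiplier is at most $C(t+\kappa^{-2})^{-1/2}$. In both cases, the $L^2$-norm of our function is $\lesssim\rho^{1/2}K^{-1}(\tr Q_K\gamma)^{1/2}$. This proves (\ref{eq:bpsi}).

For $K\leq1/\rho$ we use (\ref{eq:N}). For larger $K$ we use $\cN_K\leq C\rho^{5/3}K^{-2}$, which follows from (\ref{eq:mu}). The square of (\ref{eq:bpsi}) then has expectation $\lesssim\rho\kappa\cY/\xi_*\lesssim\rho^{14/30}\cY$. Since $\bE\sum_i1=\rho$, we conclude that
\[ |\mathrm{IV}|\lesssim\rho^{14/30}\cY+\rho^{17/30}\rho^{1/2}\rho^{7/30}\cY^{1/2}\lesssim\rho^{2/15}\cY+\cR^{1/2}\cY^{1/2}. \qedhere\]
\end{proof}

\begin{proof}[Proof of Prop. \ref{prop:lower}]
By Lemma \ref{lm:errors} and Young's inequality, the sum of the four error terms is at most $\cH/2+C\rho^{-C'\eps}\cR$ in absolute value, if $\eps$ and $\rho$ are small. The claim follows from Lemma \ref{lm:squares}.
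\end{proof}

\appendix

\section{Properties of the kernels: proof of Lemma \ref{lm:kernels}}\label{app:kernels}

{\it Part i).} Let $\phi_t=\sum_iz_ih_{t,x_i}$. From (\ref{eq:samp}) and (\ref{eq:heat}),
\begin{equation}\label{eq:phit}
\|\nabla^j\phi_t\|_\infty\lesssim\ell_t^{-j}\big(\ell_t^{-3}+\rho\big),\qquad \|(\nabla^j\phi_t)\Pi\|\lesssim\ell_t^{-j}\big(\rho^{1/2}\ell_t^{-3/2}+\rho\big).
\end{equation}
The same bounds, with $j$ raised by one on the r.h.s., hold for the $\ell^2$-valued function $(z_i\nabla h_{t,x_i})_i$. We integrate over $t\leq t_*$, noticing that a derivative acting on $\Pi$ costs a factor $C\kappa$. Together with (\ref{eq:samp}) for $\Omega^2$ and $|\nabla\Omega|^2$, this gives
\begin{equation}\label{eq:norms}
\begin{gathered}
\|\Omega\Pi\|\lesssim\rho^{13/30},\qquad\|(\nabla\Omega)\Pi\|\lesssim\rho^{15/30},\\
\|T^L\|\lesssim\rho^{7/30},\qquad\|\nabla T^L\|\lesssim\rho^{17/30},\qquad\|\Delta T^L\|\lesssim\rho^{21/30}.
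\end{gathered}
\end{equation}
In the same way, the columns $\mathbf\Omega=(z_i\omega_{x_i}\Pi)_i$ and $\mathbf T=(z_i\nabla_iT^L_{x_i})_i$ satisfy
\begin{equation}\label{eq:columns}
\|\mathbf\Omega\|\lesssim\rho^{13/30},\qquad\|\mathbf T\|\lesssim\rho^{17/30},\qquad\|\nabla\mathbf T\|\lesssim\rho^{21/30}.
\end{equation}
The bounds on $T$ and $\nabla T$ follow from (\ref{eq:norms}).

Let $h$ be supported in a ball of radius $d\leq C/\kappa$ around $x$. We expand $\Pi\delta_y$ in its Taylor series at $y=x$, using that derivatives of order $j$ have norm at most $C\rho^{1/2}(2\kappa)^j$. We find
\[ \|h\Pi\|_1\leq C\rho^{1/2}\|h\|_2,\qquad \big\|h\Pi-|h\rangle\langle\Pi\delta_x|\big\|_1\leq C\rho^{1/2}\kappa d\,\|h\|_2 .\]
For $h=\nabla\omega_x$, the second bound is $C\rho^{21/30}$. Cutting $\nabla h_t$ into pieces of diameter $1/\kappa$, the first bound gives $\|(\nabla h_t)\Pi\|_1\leq C\ell_t^{-1}(\rho^{1/2}\ell_t^{-3/2}+\rho)$. The integral of this expression over $t\leq t_*$ is at most $C\rho^{17/30}$. This proves (\ref{eq:rank1}), and the bound for $\|T_i'\|_1$.

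\medskip

{\it Part ii).} By (\ref{eq:omega}) and (\ref{eq:sigma}), $|\sigma|\leq C\min\{t_*,1/D\}$. Since $\wh W=\wh W_\ell+(1+\tau)k^2\wh\omega$, the symbol of $r$ is
\begin{equation}\label{eq:rsymb}
\wh W+D\sigma=-\big(2p\cdot k+\xi_p\one(p\in P_0)\big)\wh\omega(k)+\wh W_\ell(k)e^{-t_*D}.
\end{equation}
For fixed $k$, we integrate over $p\in\Pi$ with $q=p+k\in Q$. The bounds on the densities of $\xi_p$ and of $(\xi_p,\xi_q)$ stated in Section \ref{sec:trial}, together with $\xi_*t_*\leq1$, give
\begin{equation}\label{eq:phase}
\begin{gathered}
\int\frac{dp}{A_q}\lesssim\frac\rho{\kappa^2+k^2}\,,\qquad \int\sigma^2dp\lesssim\min\Big\{\kappa t_*,\frac1{|k|},\frac\rho{k^4}\Big\},\\
\int\frac{e^{-2t_*D}}{A_q}dp\lesssim e^{-2\tau t_*k^2}\min\Big\{\kappa,\frac1{t_*|k|}\Big\}.
\end{gathered}
\end{equation}
Hence $\int(\wh W+D\sigma)^2A_q^{-1}dp\lesssim w(k)$, with
\begin{equation}\label{eq:w}
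w(k)=\rho\kappa^2\min\{\ell^4,k^{-4}\}+e^{-2\tau t_*k^2}\min\Big\{\kappa,\frac1{t_*|k|}\Big\}.
\end{equation}
We have $w(0)\leq C\kappa$ and $\rho\int w\leq C(\rho^2\kappa^2\ell+\rho t_*^{-2})\leq C\rho^{38/15}$. The bound for $r$ follows from (\ref{eq:layer}). Similarly, $\bE\|Q_\kappa T\|_2^2\lesssim\rho\kappa^2+\rho^2\vartheta\kappa t_*$, and $\bE\|Q_KT\|_2^2\lesssim\rho^2/K$ for $K>\kappa$. This gives the second bound.

\medskip

{\it Part iii).} The function $x\mapsto\langle\nabla_xT_x,Q_KZ\rangle$ has momenta $|k|\leq CK$. By Plancherel and Cauchy-Schwarz, its squared $L^2$-norm is at most
\[ \sup_k\Big(\int\frac{k^2\sigma^2}{A_q}\one(q\in Q_K)\,dp\Big)\,\|A^{1/2}Q_KZ\|_2^2 .\]
For $K=\kappa$, we use $k^2\sigma^2\leq Ct_*$, and the supremum is $\lesssim\kappa t_*$. For $K>\kappa$, it is at most $C\rho K^{-4}$. In both cases it is $\lesssim\rho^{9/10}K^{-4}$. The claim follows from (\ref{eq:samp}) and the triangle inequality.

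\medskip

{\it Part iv).} We go through the terms in (\ref{eq:M}), using (\ref{eq:norms}) and (\ref{eq:columns}). From (\ref{eq:rsymb}),
\[ r=Q\big(2(\nabla\Omega)\cdot\nabla-\Omega\xi P_0\big)\Pi+Qe^{-t_*A}\phi_{t_*}e^{-t_*B}\Pi .\]
Writing $(\nabla\Omega)=[\nabla,\Omega]$, we get
\[ \|r^*T\|\lesssim\kappa\|\Omega\Pi\|\big(\|\nabla T\|+\kappa\|T\|\big)+\rho\|T\|\lesssim\rho^{37/30}. \]
The operators $T^{L*}AT^L$ and $T^{S*}AT^L$ have norm $\lesssim\rho^{34/30}$. The same is true for the terms in $\sum_iT_i'^*\cdot T_i'$ that contain $T^L$. Indeed, writing $(\nabla\omega_x)=[\nabla,\omega_x]$, they are bounded by $\|\mathbf T\|^2+C\|\mathbf\Omega\|(\|\nabla\mathbf T\|+\kappa\|\mathbf T\|)$.

In the terms that only contain $T^S$, we write $Q=1-\Pi$. Up to operators with norm $\lesssim\rho^{38/30}$, we find
\[ T^{S*}AT^S=\Pi|\nabla\Omega|^2\Pi,\qquad \sum_iz_i^2\,\nabla_iT^{S*}_{x_i}\cdot\nabla_iT^S_{x_i}=\sum_iz_i^2\,\Pi|\nabla\omega_{x_i}|^2\Pi .\]
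We include in $M_2$ the negligible terms proportional to $z_i-z_i^2$, and the terms $\nabla\omega_{x_i}\cdot\nabla\omega_{x_j}$ with $i\neq j$. Since $\|\Pi h\Pi\|_1\leq C\rho\|h\|_1$, we have $\bE\|M_2\|_1\leq C\rho^3\|\nabla\omega\|_1^2+C\rho^{10}\leq C\cR$.

We are left with $\sum_iz_i\Pi\mu_{x_i}\Pi$, where $\mu=2W-U-(1+\tau)|\nabla\omega|^2$. This measure has bounded variation and is supported in $|x|\leq4\ell$. By (\ref{eq:omega}), its total mass is $g+O(1/\ell)$. For $u\in\operatorname{Ran}\Pi$, it follows that
\[ \Big|\int\mu_{x_i}|u|^2-g|u(x_i)|^2\Big|\leq C\sup_{B_{4\ell}(x_i)}\big(\ell^{-1}|u|^2+\ell\,|u||\nabla u|\big). \]
Summing as in (\ref{eq:samp}), we can replace $\mu$ by $g\delta_0$, with an error of norm $\lesssim\rho(\ell^{-1}+\kappa\ell)\lesssim\rho^{34/30}$.

\medskip

{\it Part v).} Let $a,a'$ be Fourier multipliers with $\|a'\|\leq1$, and let $\phi$ be a real function, possibly $\ell^2$-valued. The row of $a\phi a'$ at $y$ then has norm at most $\|\phi\,a^*\delta_y\|_2$. By (\ref{eq:norms}) and (\ref{eq:samp}), the operator $\Pi\Omega P$ contributes $\lesssim\rho^{1/2}\rho^{13/30}$ to each of the three row norms. By (\ref{eq:phit}), the times $t\geq\kappa^{-2}$ in (\ref{eq:Tx}) contribute
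\[ \lesssim\rho\int_{\kappa^{-2}}^{t_*}(\kappa/t)^{1/2}dt\lesssim\rho^{1/2}\rho^{17/60}. \]
For $t\leq\kappa^{-2}$, we write $Qe^{-tA}=e^{t\kappa^2}e^{t\Delta}-\Pi e^{-t\xi}$. By (\ref{eq:phit}), the second term contributes $\lesssim\rho^{1/2}\kappa$. All these contributions are $\lesssim\rho^{1/2}\ell^{-2}$, since $\ell^{-2}=\rho^{8/30}$.

The remaining part of the row is, up to the sign,
\[ \int_0^{\kappa^{-2}}dt\int dy'\,e^{t\Delta}(y,y')\,\phi_t(y')\,e^{t\kappa^2}(e^{-tB}P)(y',\cdot). \]
Its derivatives with respect to $y$ and $X$, at fixed weights $z_i$, have norm $\lesssim\rho^{1/2}\int\ell_t^{-4}dt\lesssim\rho^{1/2}\ell^{-2}$. This proves the first bound.

For the second bound, we replace $e^{t\kappa^2}(e^{-tB}P)(y',\cdot)$ by $P(y,\cdot)$. The difference has norm at most $C\rho^{1/2}(\kappa|y-y'|+t\kappa^2)$, which leads to an error $\lesssim\rho^{1/2}\kappa$. What is left is
\[ P(y,\cdot)\sum_jz_j\,\ph(y-x_j),\qquad \ph=\int_0^{\kappa^{-2}}e^{(1+\tau)t\Delta}W_\ell\,dt .\]
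As in (\ref{eq:heat}), $|\ph(x)|\leq Ce^{-\kappa|x|}/|x|$. On $\bR^3$, the integral over all $t>0$ equals $(1-\chi(x/\ell))(1-f(x))$, which vanishes for $|x|\leq2\ell$. The integral over $t\geq\kappa^{-2}$ is at most $C\kappa$. Hence $|\ph(x)|\leq C\kappa$ for $|x|\leq2\ell$, and the claim follows.

\medskip

{\it Part vi).} We insert $T=\sum_iz_iT_{x_i}$ in (\ref{eq:Q}) and separate the diagonal terms. Up to negligible errors, we obtain
\begin{equation}\label{eq:Qsplit}
\cQ=\rho\rho_F\Big(2g-\int U\Big)+\rho\iint\big(D\sigma^2+2\wh W\sigma\big)dp\,dk+\bE\sum_{i\neq j}z_iz_j\,\cV(x_i-x_j),
\end{equation}
where all integrals are restricted to $p\in P$ and $q\in Q$, and
\[ \wh\cV(k)=\int\big((A_q+B_p)\sigma^2+2\wh W\sigma\big)dp .\]
By (\ref{eq:phase}), $|\wh\cV(k)|\lesssim\rho/(\kappa^2+k^2)$. For $|k|\geq1$, we also have the integrable bound $C\rho(\wh W^2+\wh W_\ell^2)/k^2$. Thus $\|\cV\|_\infty\lesssim\rho$ and $\int|\wh\cV|/|k|\lesssim\rho$. We claim that $\|\cV\|_1\lesssim\kappa$.

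Consider first $(1-\chi(k/2\kappa))\wh\cV$, for which the restriction $q\in Q$ is automatic. For fixed $p$, the integrand $v(k)$ is smooth, with $|\nabla^jv|\leq C\kappa^{-j}k^{-2}$ for $j\leq2$. Its inverse Fourier transform has $L^1$-norm at most $C\|v\|_2^{1/4}\|\Delta v\|_2^{3/4}\leq C\kappa^{-2}$. Integration over $p$ gives $C\kappa$.

In $\chi(k/2\kappa)\wh\cV$, we have $|q|\leq9\kappa$, and we insert (\ref{eq:Tx}). A symbol $\wh h(k)a(q)a'(p)$ contributes at most $\|h\|_1\|a\|_2\|a'\|_2$ to $\|\cV\|_1$. The second bound in (\ref{eq:heat}) also holds on $|q|\leq9\kappa$, and a factor $A_q$ or $B_p$ costs $C/(t+\kappa^{-2})$. The terms with $T^L$ are therefore bounded by
\[ C\int_0^{t_*}\!\!\int_0^{t_*}\frac{\kappa\,dt\,dt'}{(t+t'+\kappa^{-2})^2}+C\int_0^{t_*}\frac{\kappa\,dt}{t+\kappa^{-2}}\lesssim\kappa .\]
The operator $T^S$ has the form of the integrand at $t=0$, with weight $\|\omega\|_1\leq C\kappa^{-2}$. It obeys the same bound, and the claim is proved.

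By Cauchy-Schwarz and (\ref{eq:reg}), removing $z_iz_j$ from (\ref{eq:Qsplit}) gives a negligible error. Since $\wh\cV(0)=0$, the last term in (\ref{eq:Qsplit}) then equals $\int\wh\cV(\cS-\rho)dk$. By (\ref{eq:poisson}), it is $\lesssim\rho^2\vartheta\kappa\lesssim\cR$.

In the second term of (\ref{eq:Qsplit}), we write
\[ D\sigma^2+2\wh W\sigma=-\frac{\wh W^2}D+\frac{(\wh W+D\sigma)^2}D\,. \]
By (\ref{eq:w}), the last fraction contributes $\lesssim\cR$. Next, we replace $D$ by $D_0=q^2-p^2+\tau k^2$, and the condition $q\in Q$ by $|q|>\kappa$. This only affects $p\in P_0$ or $q\in P_0$. Since $D,D_0\geq\tau k^2$ and $|D-D_0|\leq\xi_*$, the error is at most $C\rho\kappa^2\xi_*\leq C\cR$. From (\ref{eq:defa}),
\[ \int\frac{\wh W^2}{(1+\tau)k^2}\,dk=(1+\tau)\|\nabla f\|_2^2=g-\int U .\]
Hence, up to errors $\lesssim\cR$,
\begin{equation}\label{eq:Qfin}
\cQ=g\rho\rho_F-\rho\int dk\,\wh W(k)^2\int_{|p|\leq\kappa}dp\,\Big[\frac{\one(|q|>\kappa)}{D_0}-\frac1{(1+\tau)k^2}\Big].
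\end{equation}
The inner integral is $O(\rho k^{-2})$ for all $k$, and $O(\rho\kappa^2k^{-4})$ for $|k|\geq4\kappa$. Since $W$ is even, $|\wh W^2-g^2|\leq C\min\{k^2,1\}$. We can thus replace $\wh W^2$ by $g^2$, with an error $C\rho^2\kappa^2$.

Completing the square in $D_0$ and using $\text{p.v.}\int_0^\infty(s^2-b^2)^{-1}ds=0$, we see that the principal value integral of $D_0^{-1}-((1+\tau)k^2)^{-1}$ over $k\in\bR^3$ vanishes. The second term in (\ref{eq:Qfin}) is therefore $(2\pi)^{-6}g^2\rho\kappa^4I_\tau$, with the Lebesgue integral
\[ I_\tau=\text{p.v.}\int_{|p|,|q|\leq1}\frac{d^3p\,d^3q}{q^2-p^2+\tau|q-p|^2}\,. \]
Let $z$ be the component of $(p+q)/2$ along $k$. The denominator equals $|k|(\tau|k|+2z)$. At fixed $k$ and $z$, the domain is a disc of area $\pi(1-(|z|+|k|/2)^2)$. Substituting $|k|=2sv$ and $|z|=s(1-v)$, with $s,v\in[0;1]$, we find
\[ I_\tau=4\pi^2\tau\;\text{p.v.}\int_0^1\frac{v^2\,dv}{\tau^2v^2-(1-v)^2}=4\pi^2\tau\,\frac{\tau^2-1-2\log\tau}{(1-\tau^2)^2}\,. \]
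With $g=4\pi(1+\tau)\fa$ and $\kappa^3=6\pi^2\rho_F$, we conclude that $(2\pi)^{-6}g^2\rho\kappa^4I_\tau=g\rho\rho_F\,c_\tau\kappa\fa$, with $c_\tau$ as in (\ref{eq:ctau}). \qed

\end{document}
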